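\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\rmd}{\mathrm d}
\newcommand{\bfi}{\mathbf i}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}
\title[Mixing for the weakly damped stochastic NLS equation]{Weakly damped stochastic NLS equation with degenerate white noise: Adaptive time-stepping estimates and mixing}
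\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unique ergodicity for the damped defocusing nonlinear Schr\"odinger equation with additive white-in-time noise on the torus of dimension $d\le3$. The damping may be arbitrarily weak, and the noise may act on only $d+1$ Fourier modes. The nonlinearity is any odd power for $d\le 2$ and is cubic for $d=3$. The law of the solution approaches the invariant measure faster than any power of time. Two pathwise estimates, obtained by adaptive time-stepping, replace the smoothing and the exponential moments on which the parabolic theory rests. One shows that the linearized flow contracts high frequencies at the rate of the damping. The other bounds the logarithm of its norm by a polynomial in the energy. A mean-square error bound for time averages follows.
\end{abstract}
\maketitle

\section{Introduction}

The damped and randomly forced nonlinear Schr\"odinger (NLS) equation describes weakly dissipative waves that receive energy at a few large scales. It is a basic model in nonlinear optics and wave turbulence. We consider
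\begin{equation}\label{snls}
\rmd u=\big(\bfi\Delta u-\bfi|u|^{2\sigma}u-\alpha u\big)\rmd t+\rmd W(t)\quad\text{in }(0,\infty)\times\bbT^d,
\end{equation}
where $\bbT^d=(\bbR/2\pi\bbZ)^d$ and $\alpha>0$. Throughout, either $d\in\{1,2\}$ and $\sigma\in\mathbb N_+$, or $d=3$ and $\sigma=1$. The noise is
\[
W(t)=\sum_{k\in\bbZ^d}b_k\beta_k(t)e_k,\qquad e_k(x)=e^{\bfi k\cdot x},\qquad b_k\ge0,\qquad \sum_k(1+|k|^2)^3b_k^2<\infty,
\]
where the real and imaginary parts of the $\beta_k$ are independent standard Brownian motions. We call $\ZZ:=\{k:b_k>0\}$ the set of forced modes.

The long-time behavior of such equations has been studied for two decades. We refer to \cite{CM} for well-posedness on tori, to \cite{EKZ,BFZ2} for the existence of invariant measures, and to \cite{CHW} for their numerical approximation. Uniqueness is harder, since the equation has no smoothing effect. Debussche and Odasso \cite{DO} proved polynomial mixing for the one-dimensional cubic equation when sufficiently many modes are forced, their number depending on the damping. In higher dimensions, uniqueness was obtained in \cite{BFZ1,BFZ2} for large damping. For \emph{bounded} noise in one dimension, exponential mixing is proved in \cite{CXZZ} with localized forcing and in \cite{CXZ} with two forced modes. For parabolic equations, on the other hand, Hairer and Mattingly \cite{HM06,HM11} showed that white noise on a few modes suffices at every viscosity. To our knowledge, uniqueness for \eqref{snls} with small $\alpha$ has remained open when $d\ge2$. With a finite set $\ZZ$ independent of $\alpha$, it has remained open even when $d=1$. This paper has two aims:
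\begin{itemize}
\item[(i)] To show that \eqref{snls} has exactly one invariant measure for every $\alpha>0$, provided that the differences of the forced modes generate $\bbZ^d$. For example, $\ZZ$ may consist of the origin and the $d$ unit vectors.
\item[(ii)] To show that the law of every finite-energy solution converges to this measure faster than any power of time.
\end{itemize}
The precise statement is Theorem \ref{main}. We do not obtain an exponential rate.

The one-step estimate in the proof of Lemma \ref{high} is modeled on an argument of Chen, Dang and Hong \cite{CDH}, developed for the numerical analysis of a one-dimensional conservative equation. They separate the deterministic and stochastic parts of the dynamics and let the timestep depend on the current state. In an exponential Euler step, the first-order change of the mass vanishes by the Hamiltonian structure, and the step rule absorbs the second-order change. This gives an almost sure bound. We apply a similar step rule to the linearization of \eqref{snls}. There the first-order change does not vanish, but it oscillates rapidly at high frequencies. Hence high frequencies contract at the rate $\alpha$ along every trajectory, however large. A second step rule bounds the logarithm of the norm of the linearized flow by a polynomial in the energy. The first property is related to the weak compactness used by Ghidaglia \cite{Gh} for deterministic attractors and to the asymptotic compactness of the linearization in \cite{CXZ}.

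The low frequencies are controlled by a shift of the noise. Here we follow Shirikyan \cite{Sh} and Kuksin, Nersesyan and Shirikyan \cite{KNS}, who treat bounded noise. The range of the control operator is identified by a pathwise argument in the spirit of \cite{MP,FS}, together with a generation of modes as in \cite{Sa}. The gradient estimates of \cite{HM06,HM11} require moments of the linearized flow, which we do not have. We show instead that the \emph{logarithm} of the distance between two coupled solutions has negative drift, for which polynomial moments of the energy are enough.

Section \ref{sec2} contains the two adaptive time-stepping estimates and the moment bounds. In Section \ref{sec3} we construct the control. Section \ref{sec4} is concerned with mixing.

We finish the introduction with some notation. The torus carries the normalized Lebesgue measure. The space $\bbH:=L^2(\bbT^d;\mathbb C)$ is regarded as a real Hilbert space, with $\<u,v\>:=\mathrm{Re}\int u\bar v\,\rmd x$ and norm $\|\cdot\|$. Linear maps are real-linear. We write $\|u\|_{\bbH^s}:=\|(1-\Delta)^{s/2}u\|$ and $\|u\|_q:=\|u\|_{L^q}$. Let $S(t):=e^{\bfi t\Delta}$, and let $\Pi_N$ be the projection onto the modes $|k|\le N$. Put $f(z):=|z|^{2\sigma}z$. Its real derivative is the symmetric map
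\[
f'(z)\xi=(\sigma+1)|z|^{2\sigma}\xi+\sigma|z|^{2\sigma-2}z^2\bar\xi .
\]
Note that $\bbH^1\subset L^{4\sigma+2}$. We set
\[
\HH(u):=\frac12\|u\|_{\bbH^1}^2+\frac{1}{2\sigma+2}\|u\|_{2\sigma+2}^{2\sigma+2},\qquad V:=1+\HH,\qquad B_R:=\{u\in\bbH^1:V(u)\le R\}.
\]
Each $B_R$ is compact in $\bbH$. Let $\WW:=\{\omega\in\mathcal C([0,1];\bbH^3):\omega(0)=0\}$, with the supremum norm. Constants $C$ may depend on $d,\sigma,\alpha,(b_k)$, and further dependence is indicated where it matters.

\section{The adaptive time-stepping estimates}\label{sec2}

In this section, we first solve \eqref{snls} for a fixed noise path and prove the two pathwise estimates. Then we derive the moment bounds. No condition on $\ZZ$ is needed here.

We use the Strichartz estimate of Bourgain and Demeter \cite{BD}: if $g=\Pi_Ng$, $p\ge 2(d+2)/d$ and $\varepsilon>0$, then
\[
\|S(\cdot)g\|_{L^p([0,1]\times\bbT^d)}\le C(p,\varepsilon)N^{\frac d2-\frac{d+2}p+\varepsilon}\|g\|.
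\]
Fix $p=\max\{6,2\sigma+1\}$ if $d\le2$ and $p=\frac72$ if $d=3$. Then $p>2\sigma$, and we can fix $\gamma\in(\frac d2-\frac2p,1)$. The Bernstein inequality and a dyadic decomposition give $\|S(\cdot)g\|_{L^p(0,1;L^\infty)}\le C\|g\|_{\bbH^\gamma}$. Hence, by the Minkowski inequality, a solution of $\dot y=\bfi\Delta y+g$ on $I=[t_0,t_1]\subset[0,1]$ satisfies
\begin{equation}\label{stri}
\|y\|_{L^p(I;L^\infty)}\le C\Big(\|y(t_0)\|_{\bbH^\gamma}+\int_I\|g\|_{\bbH^\gamma}\rmd t\Big).
\end{equation}

Given $u_0\in\bbH^1$ and $\omega\in\WW$, we split off the noise. A \emph{solution with data $(u_0,\omega)$} on $I=[0,t_1]$ is a function $u\in X(I):=\mathcal C(I;\bbH^1)\cap L^p(I;\mathcal C(\bbT^d))$ such that $y:=u-\omega$ solves
\begin{equation}\label{split}
\dot y=\bfi\Delta y+g,\qquad g:=-\bfi f(u)-\alpha u+\bfi\Delta\omega,\qquad y(0)=u_0 .
\end{equation}
With $m:=\|u\|_\infty+\|v\|_\infty$, we have $\|f(u)-f(v)\|\le Cm^{2\sigma}\|u-v\|$ and
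\begin{equation}\label{nonl}
\|f(u)-f(v)\|_{\bbH^1}\le Cm^{2\sigma}\|u-v\|_{\bbH^1}+Cm^{2\sigma-1}\|u-v\|_\infty\|v\|_{\bbH^1}.
\end{equation}
Put $\kappa:=2\sigma p/(p-2\sigma)$. If $1+\|u_0\|_{\bbH^1}+\|\omega\|_\WW\le\rho$, then \eqref{stri}, \eqref{nonl} and the H\"older inequality in time show that the Duhamel map is a contraction on a ball of radius $C\rho$ in $X([0,c\rho^{-\kappa}])$. This is the local theory of \cite{BGT}. Its fixed point is Lipschitz in $(u_0,\omega)\in\bbH^1\times\WW$ on this set of data. Solutions are unique by the Gr\"onwall inequality in $\bbH$, and they continue as long as their $\bbH^1$-norm is bounded.

For a solution on $[0,1]$, let $\rho(u):=1+\sup_{t\le1}\|u(t)\|_{\bbH^1}+\|\omega\|_\WW$.

\begin{lemma}\label{path}
Let $u,v$ be solutions on $[0,1]$ with data $(u_0,\omega)$ and $(v_0,\omega')$. Then
\begin{equation}\label{poly}
\int_0^1\|u\|_\infty^{2\sigma}\rmd t\le C\rho(u)^\kappa .
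\end{equation}
Moreover, if $\rho(u),\rho(v)\le\rho$, then
\begin{equation}\label{stab}
\sup_{t\le1}\|u-v\|+\|u-v\|_{L^p(0,1;L^\infty)}\le C(\rho)\big(\|u_0-v_0\|+\|\omega-\omega'\|_\WW\big)^{1-\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Choose $0=t_0<\dots<t_M=1$ such that $\int_{T_m}\|u\|_\infty^{2\sigma}\rmd t=1$ on each step $T_m:=[t_m,t_{m+1}]$ except the last, where the integral is at most $1$. By \eqref{nonl} with $v=0$, we have $\int_{T_m}\|g\|_{\bbH^1}\rmd t\le C\rho(u)$. So \eqref{stri} gives $\|u\|_{L^p(T_m;L^\infty)}\le C\rho(u)$. On each step except the last, the H\"older inequality yields
\[
1\le|T_m|^{1-2\sigma/p}\big(C\rho(u)\big)^{2\sigma}.
\]
Thus $M\le C\rho(u)^\kappa$, which proves \eqref{poly}.

Let $e:=\|u_0-v_0\|+\|\omega-\omega'\|_\WW$. Subtracting the two equations \eqref{split} and using \eqref{poly} and the Gr\"onwall inequality, we get $\sup_t\|u-v\|\le C(\rho)e$. The difference of the two sources $g$ is therefore bounded by $C(\rho)e$ in $L^1(0,1;\bbH)$ and by $C(\rho)$ in $L^1(0,1;\bbH^1)$. Interpolation and \eqref{stri} give \eqref{stab}.
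\end{proof}

For two solutions $u,v$ and $w:=v-u$, we can write $f(v)-f(u)=aw+F\bar w$, where
\begin{equation}\label{coef}
a:=(\sigma+1)\int_0^1|u+\theta w|^{2\sigma}\rmd\theta,\qquad F:=\sigma\int_0^1|u+\theta w|^{2\sigma-2}(u+\theta w)^2\rmd\theta .
\end{equation}
This leads to the linear equation
\begin{equation}\label{lin}
\dot\xi=\bfi\Delta\xi-\alpha\xi-\bfi(a\xi+F\bar\xi),\qquad a,F\in L^1(0,1;\mathcal C(\bbT^d)),\quad a\text{ real-valued}.
\end{equation}
Denote its propagator on $\bbH$ by $J_{s,t}$, or by $J^{u,v}_{s,t}$ when the coefficients are \eqref{coef}. The case $v=u$ is the linearization along $u$. By the Duhamel formula, $J_{s,t}$ depends continuously on $(a,F)$ in the operator norm, uniformly in $s\le t$. Since $a$ is real,
\begin{equation}\label{mass}
\frac{\rmd}{\rmd t}\|\xi\|^2=-2\alpha\|\xi\|^2+2\,\mathrm{Im}\int F\bar\xi^{\,2}\rmd x,\qquad\text{so}\qquad\|J_{s,t}\|\le\exp\int_0^1\|F\|_\infty\rmd r .
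\end{equation}
The next lemma shows that $F$ has no effect on the norm at high frequencies.

\begin{lemma}\label{high}
For all coefficients as in \eqref{lin}, $\displaystyle\lim_{N\to\infty}\|J_{0,1}(\mathrm{Id}-\Pi_N)\|\le e^{-\alpha}$.
\end{lemma}
\begin{proof}
After multiplying $\xi$ by $e^{\alpha t}$, we may take $\alpha=0$. The norms in question are nonincreasing in $N$, and unit vectors $\xi^N\in\ker\Pi_N$ converge weakly to zero. So it suffices to show that $\limsup_n\|J_{0,1}\xi^n\|\le1$ whenever $\|\xi^n\|\le1$ and $\xi^n\rightharpoonup0$.

\textit{Step 1: The one-step estimate.} Let $\Lambda(t):=1+\|a(t)\|_\infty+\|F(t)\|_\infty$ and $\delta\in(0,1)$. Choose the steps $T_m=[t_m,t_{m+1}]$, $0\le m<M$, by the rule
\[
\int_{T_m}\Lambda\,\rmd t=\delta,
\]
the last step being shortened so that $t_M=1$. Then $|T_m|\le\delta$ and $M\le1+\delta^{-1}\int_0^1\Lambda\,\rmd t$. Let $G_m$ be the time average of $F$ over $T_m$, and let $\eta_m:=\int_{T_m}\|F-G_m\|_\infty\rmd t$. We have $\sum_m\eta_m\to0$ as $\delta\to0$. Indeed, this is clear if $F$ is continuous in time. The general case follows by density, because averaging is a contraction on $L^1(0,1;\mathcal C(\bbT^d))$.

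Let $\xi$ solve \eqref{lin}, and put $\xi_m:=\xi(t_m)$ and $z(t):=S(t-t_m)\xi_m$. The Duhamel formula gives $\|\xi(t)-z(t)\|\le(e^\delta-1)\|\xi_m\|\le2\delta\|\xi_m\|$ on $T_m$. In \eqref{mass} we replace first $\xi$ by $z$ and then $F$ by $G_m$. This gives
\begin{equation}\label{onestep}
\|\xi_{m+1}\|^2\le(1+16\delta^2+2\eta_m)\|\xi_m\|^2+2\Big|\int_{T_m}\!\int G_m\bar z^{\,2}\rmd x\,\rmd t\Big| .
\end{equation}

\textit{Step 2: The oscillatory term.} Let $G\in\mathcal C(\bbT^d)$, $N\ge1$ and $\Pi_Ng=0$. Define
\[
Q(g):=\int_0^\infty\!\!\int G\,(e^{r\Delta}\bar g)^2\rmd x\,\rmd r,\qquad\text{so that}\qquad|Q(g)|\le\frac{\|G\|_\infty\|g\|^2}{2N^2}.
\]
For a trigonometric polynomial $g=\sum c_ke_k$,
\[
Q(S(t)g)=\sum_{k,l}\frac{\bar c_k\bar c_l\,e^{\bfi t(|k|^2+|l|^2)}}{|k|^2+|l|^2}\int Ge_{-k-l}\,\rmd x,\qquad\frac{\rmd}{\rmd t}Q(S(t)g)=\bfi\int G\,\big(\overline{S(t)g}\big)^2\rmd x .
\]
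By density, for all $g\in\ker\Pi_N$ and $\tau>0$,
\begin{equation}\label{osc}
\Big|\int_0^\tau\!\!\int G\,\big(\overline{S(t)g}\big)^2\rmd x\,\rmd t\Big|\le N^{-2}\|G\|_\infty\|g\|^2 .
\end{equation}

Now let $\xi(0)=\xi^n$. For fixed $\delta$ and $m$, the vectors $\xi_m^n=J_{0,t_m}\xi^n$ converge weakly to zero, so $\Pi_N\xi^n_m\to0$ for each $N$. By \eqref{osc}, the last term of \eqref{onestep} tends to zero as $n\to\infty$. Iteration gives
\[
\limsup_{n\to\infty}\|J_{0,1}\xi^n\|^2\le\exp\Big(16M\delta^2+2\sum_m\eta_m\Big).
\]
The right-hand side tends to $1$ as $\delta\to0$.
\end{proof}

\subsection{Moment analysis}
We now take $\omega=W$ and concatenate unit time intervals. The construction above gives an adapted maximal solution of \eqref{snls}.

\begin{prop}\label{mom}
For every $u_0\in\bbH^1$, the solution is a.s.\ global. For every $n\ge1$ there is $C_n\ge1$ such that
\begin{gather}
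\bbE V(u(t))^n\le e^{-\alpha t}V(u_0)^n+C_n,\qquad t\ge0,\label{lyap}\\
\bbE\rho(u)^n\le C_nV(u_0)^n,\qquad\bbE\Big(\int_0^1\|u\|_\infty^{2\sigma}\rmd t\Big)^n\le C_nV(u_0)^{\kappa n}.\label{mom2}
\end{gather}
\end{prop}
\begin{proof}
Apply the It\^o formula to $\HH(\Pi_Nu)$, where $\HH'(u)=(1-\Delta)u+f(u)$. The Hamiltonian part of the drift contributes
\[
\big\<\HH'(\Pi_Nu),\,\bfi\Pi_N\big(f(\Pi_Nu)-f(u)\big)\big\>.
\]
On compact subintervals of the lifespan, $\Pi_Nu\to u$ in $X$ by \eqref{stri} and \eqref{split}. Hence $f(\Pi_Nu)\to f(u)$ in $L^1_t\bbH^1$ by \eqref{nonl}, and this contribution vanishes in the limit.

Let $\theta:=\sigma/(\sigma+1)<1$. We have $\<\HH'(u),u\>\ge2\HH(u)$. The It\^o correction is at most $C(1+\|u\|_{2\sigma}^{2\sigma})\le CV^\theta$. The quadratic variation has density at most $C(\|u\|_{\bbH^1}^2+\|u\|_{2\sigma+1}^{4\sigma+2})\le CV^{1+\theta}$. Therefore $V(u)^n$ has drift at most
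\[
-2\alpha nV^{n-1}\HH+C(n)V^{n-1+\theta}\le-\alpha V^n+C(n).
\]
Localization gives global existence and \eqref{lyap}. The Burkholder--Davis--Gundy inequality and \eqref{lyap} with exponent $2n$ give the first bound in \eqref{mom2}. The second follows from \eqref{poly}.
\end{proof}

By pathwise uniqueness, the solutions form a Markov process on $\bbH^1$. We denote its semigroup by $P_t$. Let $O_r:=\{u:\|u\|_{\bbH^1}\le r/2\}$.

\begin{lemma}\label{irred}
Let $R\ge1$ and $r>0$. For all large integers $T$, $\inf_{u_0\in B_R}\bbP(u(T)\in O_r)>0$.
\end{lemma}
\begin{proof}
With zero noise, the preceding computation gives $\HH(u(t))\le e^{-2\alpha t}\HH(u_0)$. So for large $T$, all noise-free solutions starting in $B_R$ lie in $O_{r/2}$ at time $T$. Apply the local Lipschitz dependence on the data on finitely many intervals, whose length depends only on $R$. It yields $\eta>0$ such that $u(T)\in O_r$ for all $u_0\in B_R$ whenever $\sup_{t\le T}\|W(t)\|_{\bbH^3}\le\eta$. This event has positive probability, since a centered Gaussian measure on a separable Banach space charges every ball around the origin.
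\end{proof}

\section{Contraction by a shift of the noise}\label{sec3}

In this section, we combine Lemma \ref{high} with a control of the low frequencies. From now on we impose the following condition.

\begin{assumption}\label{gen}
The set $\{l-k:k,l\in\ZZ\}$ generates the group $\bbZ^d$.
\end{assumption}

Let $(h_i)_{i\ge1}$ enumerate the paths $t\mapsto b_kce_k\int_0^t\chi(r)\rmd r$, where $k\in\ZZ$, $c\in\{1,\bfi\}$ and $\chi$ runs through an orthonormal basis of $L^2(0,1;\bbR)$. They form an orthonormal basis of the Cameron--Martin space of $W|_{[0,1]}$. The corresponding coordinates $\zeta_i$ of $W$ are independent standard Gaussian variables and generate its $\sigma$-algebra. Moreover, $W-\sum_{i\le n}\zeta_ih_i$ is independent of $(\zeta_1,\dots,\zeta_n)$. For a real sequence $x$ with finitely many nonzero terms, put
\[
\cA^{u,v}x:=\sum_ix_i\int_0^1J^{u,v}_{t,1}\dot h_i(t)\,\rmd t .
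\]

\begin{prop}\label{dense}
Let $u$ be the solution of \eqref{snls} with a given $u_0\in\bbH^1$. Under Assumption \ref{gen}, the range of $\cA^{u,u}$ is a.s.\ dense in $\bbH$.
\end{prop}
\begin{proof}
\textit{Step 1: A property of the noise path.} Let $E:=\{e_k,\bfi e_k:k\in\ZZ\}$. Almost surely, the following holds for a.e.\ $s\in(0,1)$. For each $e'\in E$ and $\ell\in\mathbb N_+$, there is a sequence $\delta_n\downarrow0$ such that
\begin{equation}\label{rough}
\sup_{0\le\theta\le1}\big\|\delta_n^{-1/2}\big(W(s+\theta\delta_n)-W(s)\big)-\ell\theta e'\big\|_{\bbH^3}<1 .
\end{equation}
To see this, fix $s,e',\ell$. By scaling, the inequality with $2^{-n}$ in place of $\delta_n$ has a probability independent of $n$. This probability is positive, because $\theta\mapsto\ell\theta e'$ is a Cameron--Martin path. So the inequality holds for infinitely many $n$ with positive probability, and then with probability one by the Blumenthal zero-one law. The Fubini theorem gives the assertion. We fix a path with this property for which $u$ exists on $[0,1]$. The rest of the proof is deterministic.

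Let $\psi_1\in\bbH$ be orthogonal to the range of $\cA^{u,u}$, and put $\psi(t):=(J^{u,u}_{t,1})^*\psi_1$. Then $\psi\in\mathcal C([0,1];\bbH)$ solves
\begin{equation}\label{adj}
\dot\psi=\bfi\Delta\psi+\alpha\psi-f'(u)(\bfi\psi),
\end{equation}
and $\<\psi(t),e'\>=0$ for all $t$ and all $e'\in E$. We must show that $\psi=0$.

The right-hand side of \eqref{adj} is bounded in $\bbH^{-2}$, since $u$ is bounded in $L^{4\sigma}$ and $L^1\subset\bbH^{-2}$. Likewise, $y=u-W$ is bounded in $\bbH^1$ and $\dot y$ is bounded in $\bbH^{-1}$. By interpolation,
\begin{equation}\label{hold}
\|\psi(t)-\psi(s)\|_{\bbH^{-1}}+\|y(t)-y(s)\|\le C|t-s|^{1/2},
\end{equation}
with a constant depending on the path and on $\psi_1$.

\textit{Step 2: Differentiation in the forced directions.} Let $\cP(z)$ be a polynomial in $z,\bar z$ of degree at most $2\sigma$, whose coefficients are trigonometric polynomials in $x$. Then $\cP(u)\in\mathcal C([0,1];\bbH)$. We claim that
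\begin{equation}\label{claim}
\<\psi,\cP(u)\>\equiv0\text{ on }[0,1]\quad\Longrightarrow\quad\<\psi,\cP'(u)e'\>\equiv0\text{ on }[0,1]\text{ for all }e'\in E .
\end{equation}
Let $s$ satisfy \eqref{rough} and be a Lebesgue point of $u\in L^p(0,1;\mathcal C(\bbT^d))$. Then $\cP(u(s))\in\bbH^1$, and the coefficients of $\cP'(u(s))$ are bounded. Fix $\ell$. By the Lebesgue point property, there are $t_n=s+\theta_n\delta_n$ with $\theta_n\in[\frac12,1]$ such that $d_n:=u(t_n)-u(s)$ tends to zero in $L^\infty$. By \eqref{rough} and \eqref{hold},
\[
\|d_n-\delta_n^{1/2}\ell\theta_ne'\|\le C\delta_n^{1/2},
\]
where $C$ is independent of $n$ and $\ell$. The Taylor formula gives
\[
0=\<\psi(t_n)-\psi(s),\cP(u(s))\>+\<\psi(t_n),\cP'(u(s))d_n\>+O\big(\|d_n\|_\infty\|d_n\|\big).
\]
By \eqref{hold}, the first term is at most $C(s)\delta_n^{1/2}$ in absolute value. The last term is $o(\delta_n^{1/2})$. Dividing by $\delta_n^{1/2}$ and letting $n\to\infty$, we obtain
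\[
\tfrac\ell2\,|\<\psi(s),\cP'(u(s))e'\>|\le C(s)
\]
with $C(s)$ independent of $\ell$. So the inner product vanishes for a.e.\ $s$, and then for all $s$ by continuity. This proves \eqref{claim}.

\textit{Step 3: Generation of modes.} Let $\mathcal S$ be the set of $j\in\bbZ^d$ such that $\int\bar\psi(t)e_j\,\rmd x=0$ for all $t$. Then $\ZZ\subset\mathcal S$. Take $j\in\mathcal S$ and $e=ce_j$ with $c\in\mathbb C$. Testing \eqref{adj} against $e$ gives $\<\psi,\bfi f'(u)e\>\equiv0$. The polynomial $z\mapsto\bfi f'(z)e$ is homogeneous of degree $2\sigma$. We apply \eqref{claim} $2\sigma$ times and use multilinearity. This yields $\<\psi,\bfi f'(g)e\>\equiv0$ for every $g$ in the real span of $E$.

Adding the identities for $g$ and $\bfi g$ cancels the term containing $\bar e$. Since $c$ is arbitrary, $\int\bar\psi\,|g|^{2\sigma}e_j\,\rmd x\equiv0$. Take $g=e_k+ze_l$ with $k,l\in\ZZ$ and $z\in\mathbb C$. Then
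\[
|g|^{2\sigma}=(1+ze_{l-k})^\sigma(1+\bar ze_{k-l})^\sigma ,
\]
and the coefficient of $z^1\bar z^0$ is $\sigma e_{l-k}$. Hence $j+l-k\in\mathcal S$. By Assumption \ref{gen}, $\mathcal S=\bbZ^d$, and so $\psi=0$.
\end{proof}

Write $\log_\alpha x:=\max\{\log x,-\alpha\}$. The following proposition gives a contraction in the logarithmic mean.

\begin{prop}\label{local}
Let Assumption \ref{gen} hold and let $R\ge1$. There are $r_0,C_*>0$ with the following property. For $u_0,v_0\in B_R$ with $r:=\|u_0-v_0\|<r_0$, there are random variables $W'\in\WW$ and $\Gamma\in\bbR$, both Borel functions of $(u_0,v_0,W)$, such that
\begin{itemize}
\item[(i)] $\Law(W')\le(1+C_*r)\Law(W)$ as measures on $\WW$;
\item[(ii)] the solutions $u,v$ with data $(u_0,W)$ and $(v_0,W')$ satisfy $\|u(1)-v(1)\|\le e^\Gamma r$ a.s.;
\item[(iii)] $\bbE\Gamma\le-\alpha/2$, and $\bbE|\Gamma|^n\le C(R,n)$ for all $n\ge1$.
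\end{itemize}
\end{prop}
\begin{proof}
\textit{Step 1: A control for one initial datum.} Fix $u_*\in B_R$ and let $u^*$ be the solution starting from $u_*$. Put $J:=J_{0,1}^{u^*,u^*}$ and $\cA:=\cA^{u^*,u^*}$. Let $K_1,K_2,\dots$ enumerate all linear maps $K=K\Pi_N:\bbH\to\bbR^n$, with $N,n\in\mathbb N_+$, whose matrices in the real Fourier basis are rational. For such a map,
\[
J+\cA K=J(\mathrm{Id}-\Pi_N)+(J+\cA K)\Pi_N .
\]
By Lemma \ref{high}, the first summand has norm less than $e^{-7\alpha/8}$ for some random $N$. By Proposition \ref{dense}, the second can then be made arbitrarily small. Hence there is a.s.\ a first index $j=j(W)$ with $\|J+\cA K_j\|\le e^{-7\alpha/8}$.

Let $K^0:=K_{j}$ if $j\le j_0$, and $K^0:=0$ otherwise. By \eqref{mass} and \eqref{mom2}, $\log_\alpha\|J\|$ is integrable. So $\bbE\log_\alpha\|J+\cA K^0\|<-3\alpha/4$ for large $j_0$, which we now fix.

The random operator $K^0$ is bounded and takes values in a fixed finite-dimensional space of operators. We condition it on $\zeta:=(\zeta_1,\dots,\zeta_n)$ with $n$ large, then cut off and mollify. This approximates $K^0$ in probability by uniformly bounded random operators $K(\zeta):\bbH\to\bbR^n$, where $K$ is smooth and compactly supported on $\bbR^n$. By \eqref{mass}, the variables $|\log_\alpha\|J+\cA K(\zeta)\||$ are all dominated by $C+C\int_0^1\|u^*\|_\infty^{2\sigma}\rmd t$. We can therefore fix $n$ and $K$ such that
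\begin{equation}\label{star}
\bbE\log_\alpha\|J+\cA K(\zeta)\|<-3\alpha/4 .
\end{equation}

\textit{Step 2: Nearby initial data.} For $u_0,v_0\in B_R$, put $w_0:=v_0-u_0$ and
\[
W':=W+\sum_{i\le n}\big(K(\zeta)w_0\big)_ih_i .
\]
This changes only the first $n$ coordinates of $W$, by the map $\Phi(\zeta)=\zeta+K(\zeta)w_0$. The map $\Phi$ is the identity outside a fixed compact set, and $|\Phi-\mathrm{Id}|+|D\Phi-\mathrm{Id}|\le Cr$. For small $r$ it is a diffeomorphism. By the change of variables formula, the image of the standard Gaussian measure has relative density at most $1+Cr\le2$. This proves (i). In particular, $v$ exists a.s.\ on $[0,1]$ and satisfies \eqref{mom2} up to a factor $2$.

The difference $v-u$ solves \eqref{lin} with coefficients \eqref{coef} and the additional forcing $\sum_i(K(\zeta)w_0)_i\dot h_i$. Therefore
\[
v(1)-u(1)=\big(J^{u,v}_{0,1}+\cA^{u,v}K(\zeta)\big)w_0 .
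\]
So (ii) holds with $\Gamma:=\log_\alpha\|J^{u,v}_{0,1}+\cA^{u,v}K(\zeta)\|$. By \eqref{mass},
\[
|\Gamma|\le C+C\int_0^1\big(\|u\|_\infty^{2\sigma}+\|v\|_\infty^{2\sigma}\big)\rmd t,
\]
so all moments of $\Gamma$ are bounded uniformly in $u_0,v_0$.

Let $u_0,v_0\in B_R$ tend to $u_*$ in $\bbH$. The variables $\rho(u)$ and $\rho(v)$ are tight, and $\|W'-W\|_\WW\le Cr$. By \eqref{stab}, $u$ and $v$ converge to $u^*$ in $L^p(0,1;L^\infty)$ in probability. Since $p>2\sigma$, the coefficients \eqref{coef} converge in $L^1(0,1;L^\infty)$. Hence $\Gamma\to\log_\alpha\|J+\cA K(\zeta)\|$ in probability, and in $L^1$ by uniform integrability. By \eqref{star}, (i)--(iii) hold for all $u_0,v_0$ in some $\bbH$-neighborhood of $u_*$ in $B_R$.

Finally, cover the compact set $B_R$ by finitely many such open neighborhoods, and let $r_0$ be a Lebesgue number of the cover. For each pair with $r<r_0$, use the first neighborhood that contains both points.
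\end{proof}

\section{Long-time asymptotics}\label{sec4}

In this section, we iterate Proposition \ref{local} to obtain mixing. Let $\mathcal L$ be the set of functions $\varphi:\bbH\to[-1,1]$ with $|\varphi(u)-\varphi(v)|\le\|u-v\|$. Our main result is the following.

\begin{thm}\label{main}
Let $\alpha>0$ and let Assumption \ref{gen} hold. Then \eqref{snls} has a unique invariant probability measure $\mu$ on $\bbH^1$, and $\int V^n\rmd\mu<\infty$ for all $n$. For every $q>0$ there is $C(q)>0$ such that
\[
\sup_{\varphi\in\mathcal L}\big|P_t\varphi(u_0)-\mu(\varphi)\big|\le C(q)\,V(u_0)\,(1+t)^{-q},\qquad t\ge0,\quad u_0\in\bbH^1 .
\]
\end{thm}

For $\beta\in(0,1]$, to be chosen later, put $U:=1+\beta V$ and
\[
D_n:=\sup_{\varphi\in\mathcal L}\ \sup_{u,v\in\bbH^1}\frac{|P_n\varphi(u)-P_n\varphi(v)|}{U(u)+U(v)}\le1 .
\]
We first prove a renewal inequality for initial data near the origin.

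\begin{prop}\label{renew}
Under Assumption \ref{gen}, there are $r>0$ and numbers $a_k\ge0$, independent of $\beta$, such that $\sum_{k\ge1}a_k\le1$, $\sup_kk^qa_k<\infty$ for all $q$, and
\[
|P_n\varphi(u_0)-P_n\varphi(v_0)|\le e^{-\alpha n/8}+\sum_{k=1}^na_kD_{n-k}
\]
for all $n\ge0$, $\varphi\in\mathcal L$ and $u_0,v_0\in O_r$.
\end{prop}
\begin{proof}
\textit{Step 1: A Markov coupling.} Let $R$ be a large number, fixed in Step 2. Take $r_0,C_*$ from Proposition \ref{local}, and increase $C_*$ so that $C_*\ge1/r_0$. For any pair $u_0,v_0\in\bbH^1$, put $\varepsilon:=\min\{1,C_*\|u_0-v_0\|\}$ and define $(W',\Gamma)$ as follows.
\begin{itemize}
\item[(a)] If $u_0,v_0\in B_R$ and $\|u_0-v_0\|<r_0$, use Proposition \ref{local}.
\item[(b)] If $u_0,v_0\in B_R$ and $\|u_0-v_0\|\ge r_0$, let $W':=W$ and $\Gamma:=-\alpha$. Here $\varepsilon=1$.
\item[(c)] If $\max\{V(u_0),V(v_0)\}>R$, let $W':=W$ and $\Gamma:=\log_\alpha\|J^{u,v}_{0,1}\|$.
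\end{itemize}
As before, $u$ and $v$ have data $(u_0,W)$ and $(v_0,W')$. In all cases $(1-\varepsilon)\Law(W')\le\Law(W)$. So $P_1(v_0,\cdot)-(1-\varepsilon)\Law(v(1))$ is a nonnegative measure of mass $\varepsilon$. Independently of $W$, declare the step \emph{broken} with probability $\varepsilon$. Put $u_1:=u(1)$. If the step is not broken, put $v_1:=v(1)$. Otherwise draw $v_1$ from the normalization of the above measure.

Repeating this with fresh randomness gives a chain $(u_k,v_k)$ and variables $\Gamma_k$, $k\ge1$, adapted to a filtration $(\cG_k)$. Each of $(u_k)$ and $(v_k)$ is a $(\cG_k)$-Markov chain with kernel $P_1$. If step $k$ is not broken, then
\begin{equation}\label{grow}
\|u_k-v_k\|\le e^{\Gamma_k}\|u_{k-1}-v_{k-1}\| .
\end{equation}

\textit{Step 2: The drift.} Put $\Xi_k:=V(u_k)^{\kappa+1}+V(v_k)^{\kappa+1}$. In cases (a) and (b), $\bbE\Gamma\le-\alpha/2$. In case (c), \eqref{mass} and \eqref{mom2} give
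\[
\bbE|\Gamma|^n\le C(n)\max\{V(u_0),V(v_0)\}^{\kappa n}
\]
with $C(n)$ independent of $R$. Together with \eqref{lyap}, this shows that
\[
\bbE[\Gamma_{k+1}|\cG_k]\le-\frac\alpha2+\frac{c_1}{R}\,\Xi_k,\qquad\bbE[\Xi_{k+1}|\cG_k]\le e^{-\alpha}\Xi_k+c_2,
\]
where $c_1,c_2$ are independent of $R$. Let $c:=c_1/(R(1-e^{-\alpha}))$, and fix $R$ so large that $cc_2\le\alpha/4$. Then $\Theta_n:=\sum_{k=1}^n\Gamma_k+c\,\Xi_n$ satisfies
\[
\bbE[\Theta_{n+1}-\Theta_n|\cG_n]\le-\alpha/4 .
\]

Let $r$ be so small that $O_r\subset B_2$, and let $u_0,v_0\in O_r$. Denote by $M_n$ the martingale part of $\Theta_n$, with $M_0=0$. Then
\begin{equation}\label{sum}
\sum_{k=1}^n\Gamma_k\le\Theta_n\le c_3-\frac{\alpha n}4+M_n,\qquad c_3:=2^{\kappa+2}c .
\end{equation}
By \eqref{lyap} and the moment bounds on $\Gamma$, each moment of the increments of $M$ is bounded uniformly in time and in $u_0,v_0\in B_2$. The Burkholder inequality gives $\bbE|M_n|^q\le C(q)n^{q/2}$ for $q\ge2$.

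\textit{Step 3: The renewal.} For $L\ge1$, let $\tau$ be the first $n\ge1$ such that step $n$ is broken or $M_n>L+\alpha n/8$. By \eqref{grow} and \eqref{sum},
\begin{equation}\label{close}
\|u_n-v_n\|\le re^{c_3+L-\alpha n/8}\qquad\text{for }0\le n<\tau .
\end{equation}
Given $\cG_{k-1}$, step $k$ is broken with probability at most $C_*\|u_{k-1}-v_{k-1}\|$. Hence, by \eqref{close} and the Markov inequality,
\[
\bbP(\tau=k)\le Cre^{L-\alpha k/8}+C(q)(L+k)^{-q/2}\qquad\text{for all }q\ge2,
\]
with constants independent of $r$ and $L$. Define
\[
a_k:=\sup_{u_0,v_0\in O_r}\bbE\big[(2+V(u_k)+V(v_k))\mathbf 1_{\{\tau=k\}}\big].
\]
By the Cauchy--Schwarz inequality and \eqref{lyap},
\[
a_k\le C\big(re^{L-\alpha k/8}\big)^{1/2}+C(q)(L+k)^{-q/4}.
\]
Using $q=8$, choose first $L$ large and then $r$ small, so that $\sum_ka_k\le1$ and $re^{c_3+L}\le1$. As $q$ is arbitrary, $a_k$ decays faster than any power of $k$. By the Markov property,
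\begin{align*}
P_n\varphi(u_0)-P_n\varphi(v_0)={}&\bbE\big[(\varphi(u_n)-\varphi(v_n))\mathbf 1_{\{\tau>n\}}\big]\\
&+\sum_{k=1}^n\bbE\big[(P_{n-k}\varphi(u_k)-P_{n-k}\varphi(v_k))\mathbf 1_{\{\tau=k\}}\big].
\end{align*}
The first term is bounded by \eqref{close}. The others are bounded by the definition of $D_{n-k}$, since $U\le1+V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1: Decay of $D_n$.} We use a weighted argument of Harris type, as in \cite{HMH}. Take $r$ from Proposition \ref{renew} and $C_1$ from \eqref{lyap}. By Lemma \ref{irred}, there are an integer $T\ge1$ with $e^{-\alpha T}\le\frac12$ and a number $\pi_0\in(0,1)$ with the following property: two independent solutions starting in $B_{8C_1}$ both lie in $O_r$ at time $T$ with probability at least $\pi_0$. Set $\beta:=\pi_0/(12C_1)$.

Given $u_0,v_0\in\bbH^1$, let $\nu$ be the joint law at time $T$ of two independent solutions starting there. Put $x:=V(u_0)+V(v_0)$. By \eqref{lyap},
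\[
\int\big(V(u)+V(v)\big)\rmd\nu\le x/2+2C_1 .
\]
If $x\ge8C_1$, then
\[
\int\big(U(u)+U(v)\big)\rmd\nu\le2+\tfrac34\beta x\le\theta_1(2+\beta x),\qquad\theta_1:=\frac{2+6\beta C_1}{2+8\beta C_1}<1 .
\]
If $x<8C_1$, write $\nu=\pi_0\nu_1+\nu_2$, where $\nu_1$ is a probability measure on $O_r\times O_r$ and $\nu_2\ge0$. Then
\[
\int\big(U(u)+U(v)\big)\rmd\nu_2\le2(1-\pi_0)+6\beta C_1=2-\tfrac32\pi_0,
\]
and Proposition \ref{renew} applies to $\nu_1$-almost every pair. Integrating $P_n\varphi(u)-P_n\varphi(v)$ against $\nu$ and dividing by $2+\beta x$, we obtain
\begin{equation}\label{rec}
D_{n+T}\le\max\Big\{\theta_1D_n,\ \big(1-\tfrac34\pi_0\big)D_n+\frac{\pi_0}2\sum_{k=1}^na_kD_{n-k}+e^{-\alpha n/8}\Big\}.
\end{equation}

Fix $q>0$ and let $D_n^*:=\max_{j\le n}(1+j)^qD_j$. Since $(1+n+T)/(1+n-k)\le1+T+k$ for $k\le n$, dominated convergence gives
\[
\lim_{n\to\infty}\sum_{k=1}^na_k\Big(\frac{1+n+T}{1+n-k}\Big)^q=\sum_{k\ge1}a_k\le1 .
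\]
Choose $\theta_2$ with $\max\{\theta_1,1-\pi_0/4\}<\theta_2<1$. By \eqref{rec}, $(1+n+T)^qD_{n+T}\le\theta_2D_n^*+1$ for all large $n$. By induction $D^*_n$ is bounded, that is,
\begin{equation}\label{dec}
D_n\le C(q)(1+n)^{-q}.
\end{equation}

\textit{Step 2: The invariant measure.} Let $\mu_n:=n^{-1}\sum_{k<n}P_k(0,\cdot)$. By \eqref{lyap} and the compactness of $B_R$, a subsequence converges weakly on $\bbH$ to a probability measure $\mu$. By lower semicontinuity, $\mu(\bbH^1)=1$ and all moments of $V$ under $\mu$ are finite.

For $\varphi\in\mathcal L$, the function $P_1\varphi$ is bounded, and it is $\bbH$-continuous on each $B_R$ by \eqref{stab} and \eqref{mom2}. The masses of $\mu_n$ and $\mu$ outside $B_R$ are at most $C/R$. Extending $P_1\varphi|_{B_R}$ continuously to $\bbH$ with the same bound, we find that $\mu_n(P_1\varphi)\to\mu(P_1\varphi)$ along the subsequence. Hence $\mu(P_1\varphi)=\mu(\varphi)$. The class $\mathcal L$ determines Borel probability measures on $\bbH$, and therefore on $\bbH^1$. So $\mu$ is $P_1$-invariant.

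Integrating the definition of $D_n$ against $\mu(\rmd v)$ and using \eqref{dec} gives the asserted estimate at integer times. By dominated convergence, every $P_1$-invariant probability measure on $\bbH^1$ equals $\mu$. In particular, for each $s>0$, the image of $\mu$ under $P_s$ is $P_1$-invariant and equals $\mu$. Finally, for $t=n+s$ with $s\in[0,1)$, write $P_t\varphi(u_0)=\bbE P_n\varphi(u(s))$ and apply \eqref{lyap}.
\end{proof}

\begin{remark}
Theorem \ref{main} also holds for the focusing cubic equation on $\bbT^1$. The sign of the nonlinearity enters only through $\HH$. In the focusing case, take
\[
\HH(u):=\tfrac12\|u\|_{\bbH^1}^2-\tfrac14\|u\|_4^4+c_0\|u\|^6 .
\]
The Gagliardo--Nirenberg inequality gives $\|u\|_4^4\le\frac14\|u\|_{\bbH^1}^2+C\|u\|^6$. So for large $c_0$, $\HH(u)$ is comparable with $\|u\|^2_{\bbH^1}+\|u\|^6$, and $\<\HH'(u),u\>\ge\frac32\HH(u)$. The It\^o terms satisfy the bounds in the proof of Proposition \ref{mom} with $\theta=\frac23$. Thus Proposition \ref{mom} and Lemma \ref{irred} remain valid, and the other arguments are unchanged.
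\end{remark}

In practice, the invariant measure is estimated by time averages along a single trajectory. The theorem shows that these converge at the Monte Carlo rate.

\begin{coro}
Under Assumption \ref{gen}, for all $u_0\in\bbH^1$, $\varphi\in\mathcal L$ and $T\ge1$,
\[
\bbE\Big|\frac1T\int_0^T\varphi(u(t))\,\rmd t-\mu(\varphi)\Big|^2\le\frac{C\,V(u_0)}T .
\]
\end{coro}
\begin{proof}
Let $\tilde\varphi:=\varphi-\mu(\varphi)$. For $s\le t$, the Markov property, Theorem \ref{main} with $q=2$ and \eqref{lyap} give
\[
\big|\bbE[\tilde\varphi(u(s))\tilde\varphi(u(t))]\big|\le2\,\bbE\big|P_{t-s}\tilde\varphi(u(s))\big|\le C\,V(u_0)(1+t-s)^{-2}.
\]
Integrating over $0\le s\le t\le T$ completes the proof.
\end{proof}

\end{document}
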